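\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\bra}[1]{\langle #1|}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\newcommand{\braket}[2]{\langle #1|#2\rangle}
\newcommand{\ot}{\otimes}
\newcommand{\eps}{\epsilon}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbE}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\poly}{poly}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{proto}{Protocol}

\newcommand{\boxproto}[2]{\begin{center}\fbox{\begin{minipage}{0.85\textwidth}
\begin{proto}[{\bf #1}] #2 \end{proto}\end{minipage}}\end{center}}

\begin{document}

\title{The many-copy product test, tolerant testing and tensor norms}
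\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We analyse the product test of Harrow and Montanaro for an arbitrary number $k$ of copies. If a state of $n$ systems, pure or mixed, has maximum overlap $\omega$ with a pure product state, we show that it passes the $k$-copy test with probability at most $\binom{k+1/\omega-1}{k}\omega^k$. The bound involves neither $n$ nor the local dimensions, and for every $k$ it is attained whenever $1/\omega$ is an integer. For general $n$, sharp bounds were previously known only for $k=2$.

Our main application is to tolerant testing. We show that $\omega$ can be estimated to additive error $\gamma$ from $O(\gamma^{-2}\log(1/\gamma))$ copies, which is optimal up to the logarithm. The best previous bound independent of $n$ and the dimensions was $2^{\widetilde O(\gamma^{-5})}$.

We also show that a known hierarchy of eigenvalue problems for the injective tensor norm converges at rate $1/k$, uniformly over tensors of every order and dimension.
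\end{abstract}

%------------------------------------------------------------------
\section{Introduction}

A basic question about a state $\rho$ of $n$ quantum systems is how well it can be described without any correlations between them. This is measured by its \emph{product overlap}
\[
\omega(\rho):=\max\{\bra{\phi}\rho\ket{\phi} : \ket\phi=\ket{\phi_1}\ot\cdots\ot\ket{\phi_n},\ \|\ket{\phi_i}\|=1\},
\]
which for pure states is equivalent to the geometric measure of entanglement~\cite{WG03}. The maximisation has many free parameters, so one might expect that learning anything about $\omega$ requires a number of copies that grows with the size of the system. Harrow and Montanaro~\cite{HM13} showed otherwise. They proved that a test on two copies, the \emph{product test}, accepts a pure state of overlap $1-\eps$ with probability $1-\Theta(\eps)$, with universal implied constants. The exact worst case of this test has since been found~\cite{SW22,BJW26}.

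Two copies give only a coarse picture, however. A GHZ state of many qubits has $\omega=1/2$, and a maximally entangled state of two large systems has $\omega\approx0$, yet both pass with probability close to $1/2$. It is natural to try more copies. Harrow and Montanaro identified the best $k$-copy test among those that always accept product states, and left its analysis open~\cite[Section 5]{HM13}. Bao, Helsen and Nguyen~\cite{BHN26} recently proved that this test does determine $\omega$ as $k$ grows, uniformly in the size of the system. The number of copies used by their resulting estimator is exponential in the inverse of the accuracy.

\subsection{Our results}

We give a sharp analysis of the following test, which for $k=2$ is the usual product test.

\boxproto{$k$-copy product test}{\label{proto:test}
The input is $k$ copies of a state $\rho$ on $\bbC^{d_1}\ot\cdots\ot\bbC^{d_n}$.
\begin{enumerate}
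\item For each $i\in[n]$, measure whether the $k$ copies of system $i$ lie in the symmetric subspace $\Sym^k\bbC^{d_i}$.
\item Accept if and only if all $n$ answers are ``yes''.
\end{enumerate}}

Write $P_k(\rho)$ for the probability that Protocol~\ref{proto:test} accepts.

\begin{thm}\label{thm:main}
Let $\rho$ be a state on $\bbC^{d_1}\ot\cdots\ot\bbC^{d_n}$ and let $\omega=\omega(\rho)$. For every $k\ge1$,
\begin{equation}\label{eq:main}
\omega^k\;\le\;P_k(\rho)\;\le\;\prod_{j=1}^k\Big(\omega+\frac{1-\omega}{j}\Big)\;=\;\binom{k+1/\omega-1}{k}\,\omega^k .
\end{equation}
In particular, $\omega\le P_k(\rho)^{1/k}\le\omega+(1+\ln k)/k$.
\end{thm}

The lower bound is well known, and the content of the theorem is the upper bound. A maximally entangled state of Schmidt rank $m$ meets it with equality. Thus \eqref{eq:main} gives the exact worst case at $\omega=1/m$, for all $m$, all $k$ and all $n\ge2$. For fixed $\omega$ the two sides of \eqref{eq:main} differ by a factor polynomial in $k$. For fixed $k$ the worst case tends to $1/k!$ as $\omega\to0$.

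At $k=2$ the upper bound is $(1+\omega)/2$. This agrees with the exact curve of~\cite{BJW26} at the points $1/m$ and is weaker between them, so our improvement is for $k\ge3$. When $\omega$ is close to $1$, a separate argument gives a more precise estimate, again uniformly in $k$.

\begin{thm}\label{thm:small}
If $\omega(\rho)=1-\eps$ with $\eps\le1/32$, then for every $k\ge2$,
\[ P_k(\rho)\le(1-\eps)^{k-1}(1+23\eps^2). \]
\end{thm}

A two-qubit state passes with probability at least $(1-\eps)^{k-1}(1+\eps^2)$, so only the constant $23$ can be improved. These examples might suggest that the worst state is always bipartite, as it is for two copies. We show in Section~\ref{sec:optimal} that this is false for large $k$.

\subsection{Applications of the many-copy test}

In \emph{tolerant} product testing we must decide whether $\omega(\rho)\ge a$ or $\omega(\rho)\le b$, for given thresholds $a>b$. Theorem~\ref{thm:main} separates these cases once $k$ is a little larger than $1/(a-b)$, but by then both acceptance probabilities may be exponentially small. We show that the difference can nevertheless be detected with few copies, by running the test many times on the same ones.

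\begin{thm}\label{thm:tolerant}
Let $0\le b<a\le1$, $\gamma=a-b$ and $0<\delta\le1/3$. There is a test on
\[ N=O\Big(\frac1{\gamma^2}\log\frac1{\gamma\delta}\Big) \]
copies of an arbitrary state $\rho$ which accepts with probability at least $1-\delta$ if $\omega(\rho)\ge a$, and with probability at most $\delta$ if $\omega(\rho)\le b$. For constant $\delta$ it uses $2^{\widetilde O(1/\gamma)}\poly(n,\log d)$ gates, where $d=\max_id_i$.
\end{thm}

For constant $\delta$, the tester of~\cite{BHN26} uses $2^{\widetilde O(\gamma^{-5})}$ copies, and the same factor appears in its running time. In general $\Omega(\gamma^{-2}\log(1/\delta))$ copies are necessary, even for two qubits. The copy complexity in Theorem~\ref{thm:tolerant} is therefore optimal up to a factor $O(\log(1/\gamma))$, and up to a constant factor when $\delta\le\gamma$.

Our second application is classical. The squared injective norm of any tensor $X$ lies within $\|X\|_2^2/k$ of the largest eigenvalue of an explicit matrix on the $k$-th symmetric powers of its index spaces (Section~\ref{sec:tensor}).

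\subsection{Related work}

The two-copy test was introduced by Mintert, Ku\'s and Buchleitner~\cite{MKB05} and proved sound in~\cite{HM13}. Soleimanifar and Wright~\cite{SW22} found its worst case for $\omega\ge1/2$ by induction on $n$. Beckey, Jeronimo and Wu~\cite{BJW26} extended this induction to show that the worst case is $\frac12(1+m\omega^2+(1-m\omega)^2)$ for every $\omega$, where $m=\lfloor1/\omega\rfloor$. Lovitz and Lowe~\cite{LL} had obtained that curve for $n=2$.

The $k$-copy test on pure bipartite states was studied by She and Yuen~\cite{SY23} and by Bradshaw, LaBorde and Wilde~\cite{BLW23}. There $P_k$ is an explicit function of the Schmidt coefficients. For general $n$, Weinbrenner et al.~\cite{WRG26}, extending work of Friedland~\cite{Fri21}, proved that $P_k^{1/k}\to\omega$. They also considered the eigenvalues $\lambda_k$ on which our proof is based, and showed that $\lambda_k\to\omega$. Their proofs use the integral formula for the symmetric projector and the quantum de Finetti theorem, whose error terms depend on the dimension. A dimension-free de Finetti theorem in Hilbert--Schmidt norm, with error $O(k^{-1/2})$, was given by Jeronimo, Wu and Xu~\cite{JWX26}; we do not use it.

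The work closest to ours is~\cite{BHN26}, which first showed that $P_k^{1/k}$ converges uniformly, and hence that tolerant testing is possible with a number of copies independent of $n$. That proof merges the systems into a bounded number of random blocks and truncates the spectrum of each block. Ours needs neither step, and instead compares consecutive values of $k$. The harder task of finding a good product state is studied in~\cite{BBK25,BHN26}. Bakshi et al.~\cite{BBK25} also show that estimating $\omega$ to inverse-polynomial accuracy is $\mathsf{NP}$-hard, so the gate count in Theorem~\ref{thm:tolerant} is unlikely to be reducible to a polynomial in $1/\gamma$.

\subsection{Organisation}

Section~\ref{sec:overview} outlines the proofs of Theorems~\ref{thm:main} and~\ref{thm:small}, which are given in full in Appendices~\ref{app:main} and~\ref{app:small}. Section~\ref{sec:tolerant} constructs the tolerant tester, whose parameters are checked in Appendix~\ref{app:tolerant}. Section~\ref{sec:tensor} treats tensor norms, Section~\ref{sec:optimal} examines how tight our bounds are, and Section~\ref{sec:open} lists what remains open.

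\subsection{Notation}

Let $V=\bbC^{d_1}\ot\cdots\ot\bbC^{d_n}$, and abbreviate $\proj\psi$ to $\psi$. The projector onto $\Sym^k\bbC^d$ is $S_k$, with $d$ clear from context. We set
\[ H_k:=\Sym^k\bbC^{d_1}\ot\cdots\ot\Sym^k\bbC^{d_n}\subseteq V^{\ot k},\qquad H_0:=\bbC, \]
and write $\Pi_k$ for the projector onto $H_k$, so that $P_k(\rho)=\tr\Pi_k\rho^{\ot k}$. Note that $H_k\subseteq H_{k-1}\ot V$, and that $\ket\phi^{\ot k}\in H_k$ for every product state $\ket\phi$. For real $m>0$, $\binom{k+m-1}{k}$ means $m(m+1)\cdots(m+k-1)/k!$. Standard facts about $S_k$ can be found in~\cite{Har13}.

%------------------------------------------------------------------
\section{Overview of the analysis}\label{sec:overview}

Because our bounds do not depend on $n$, adding one more system costs nothing. The following standard observation therefore reduces everything to pure states.

\begin{lem}\label{lem:purify}
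Let $\ket\psi\in V\ot R$ be a purification of $\rho$, regarded as a state of $n+1$ systems. Then $\omega(\psi)=\omega(\rho)$ and $P_k(\psi)=P_k(\rho)$ for all $k$.
\end{lem}

Now fix a unit vector $\ket\psi\in V$, and feed its copies to the test one at a time. The $k$-th step is the linear map
\[ M_k:H_{k-1}\to H_k,\qquad M_k\ket g=\Pi_k(\ket g\ot\ket\psi). \]
Its adjoint contracts the last copy with $\bra\psi$. Since a map and its adjoint have equal norms, the number $\lambda_k:=\|M_k\|^2$ has two descriptions as a maximum over unit vectors:
\begin{equation}\label{eq:two}
\lambda_k=\max_{\ket g\in H_{k-1}}\big\|\Pi_k(\ket g\ot\ket\psi)\big\|^2
=\max_{\ket h\in H_k}\bra h\,I^{\ot(k-1)}\ot\psi\,\ket h .
\end{equation}
The first shows that $P_k(\psi)\le\lambda_kP_{k-1}(\psi)$. So Theorem~\ref{thm:main} follows from a stronger statement, in which the first $k-1$ registers may hold any state at all.

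\begin{thm}\label{thm:step}
For every unit vector $\ket\psi\in V$ with $\omega=\omega(\psi)$ and every $k\ge1$,
\[ \omega\le\lambda_k\le\omega+\frac{1-\omega}{k}. \]
\end{thm}

The proof has two ingredients. One is a routine estimate, of the kind used in~\cite{WRG26}, which is useful only when $k$ is very large compared with $n$ and the dimensions.

\begin{lem}\label{lem:limit}
For every $k\ge1$, $\omega\le\lambda_k\le\omega\prod_{i=1}^n\big(1+\frac{d_i-1}{k}\big)$. Hence $\lambda_k\to\omega$.
\end{lem}

The other, which is the main new step, says that $\lambda_k$ can only decrease slowly.

\begin{lem}\label{lem:slow}
For every $k\ge2$, $\lambda_k\le\frac1{k^2}+\big(1-\frac1{k^2}\big)\lambda_{k+1}$.
\end{lem}

To see why, take an optimal $\ket h$ in the second description of $\lambda_k$, and use it as $\ket g$ in the first description of $\lambda_{k+1}$. The number $\lambda_k$ is the expectation, in the state $\ket h\ot\ket\psi$, of the operator that swaps the last two copies. This swap is a tensor product over the $n$ systems. Once compressed to $\Sym^k\bbC^{d_i}\ot\bbC^{d_i}$, each factor has eigenvalue $1$ on $\Sym^{k+1}\bbC^{d_i}$ and $-1/k$ elsewhere. A product of such numbers is at most $1/k^2$ unless all of them equal $1$, however many there are. If $\lambda_k$ is large, then $\ket h\ot\ket\psi$ must therefore have large weight on $H_{k+1}$.

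The losses $1/k^2$ are summable, so the total decrease from $\lambda_k$ to its limit is $O(1/k)$. We need only the value of that limit, and the dimension-dependent rate in Lemma~\ref{lem:limit} plays no part in the final bound.

For Theorem~\ref{thm:small} we start, as in~\cite{HM13}, by expanding $\ket\psi$ around its closest product state. Every term of the remainder differs from that state on at least two systems. There are $\binom kj$ ways to choose the remainder in $j$ of the $k$ copies, but we show that symmetrisation shrinks each resulting vector by a factor of at most $(j/k)^j$. The powers of $k$ cancel, leaving a convergent series.

%------------------------------------------------------------------
\section{Tolerant testing}\label{sec:tolerant}

Estimating $P_k(\rho)$ by independent trials takes about $\omega^{-k}$ of them. We instead take $N\gg k$ copies and search among their $k$-element subsets for one that passes the test. If $\ket\phi$ is an optimal product state, then a measurement of each copy would find about $\omega N$ of them in the state $\ket\phi$, and any $k$ of those would pass. We cannot perform that measurement, because we do not know $\ket\phi$, but it can be used in the analysis.

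The search uses the alternating measurements of Marriott and Watrous~\cite{MW05}, in the form given by Harrow, Lin and Montanaro~\cite{HLM17} for their quantum OR bound. For $T\subseteq[N]$ with $|T|=k$, let $\Pi_T$ denote $\Pi_k$ acting on the copies in $T$. Define
\[ \ket u=\binom Nk^{-1/2}\sum_{|T|=k}\ket T,\qquad Q=\sum_{|T|=k}\proj T\ot\Pi_T . \]

\boxproto{Tolerant product test}{\label{proto:tolerant}
The parameters are positive integers $k\le N$ and $L$.
\begin{enumerate}
\item Start with the state $\proj u\ot\rho^{\ot N}$.
\item Repeat $L$ times:
\begin{enumerate}
\item Make the projective measurement $\{Q,I-Q\}$. On outcome $Q$, stop and accept.
\item Measure $\{\proj u,I-\proj u\}$ on the first register. On the second outcome, stop and accept.
\end{enumerate}
\item Reject.
\end{enumerate}}

\begin{lem}\label{lem:search}
Protocol~\ref{proto:tolerant} accepts with probability at most $2L\,P_k(\rho)$. It rejects with probability at most
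\[ \bbE\left[\Big(1+2L\tbinom{W}{k}\big/\tbinom Nk\Big)^{-1}\right], \]
where $W$ is binomially distributed with parameters $N$ and $\omega(\rho)$.
\end{lem}

\begin{proof}
Let $\Lambda=\binom Nk^{-1}\sum_T\Pi_T$, so that $0\le\Lambda\le I$ and $\tr\Lambda\rho^{\ot N}=P_k(\rho)$. A round that does not accept returns the first register to $\ket u$ and applies the operator $\bra u(I-Q)\ket u=I-\Lambda$ to the copies. The rejection probability is thus $\tr(I-\Lambda)^{2L}\rho^{\ot N}$. For $x\in[0,1]$ we have
\begin{equation}\label{eq:scalar}
1-2Lx\le(1-x)^{2L}\le(1+2Lx)^{-1},
\end{equation}
and the left inequality proves the first claim.

Let $\ket\phi$ be a product state attaining $\omega(\rho)$. Let $\phi^{(j)}$ be its projector on copy $j$, and set $\widehat W=\sum_{j=1}^N\phi^{(j)}$. The $\phi^{(j)}$ are commuting projectors and $\Pi_T\ge\prod_{j\in T}\phi^{(j)}$. Summing over $T$ gives $\Lambda\ge\binom{\widehat W}{k}/\binom Nk$. Inversion reverses the order of positive definite matrices, so the right inequality in \eqref{eq:scalar} yields
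\[ (I-\Lambda)^{2L}\le(I+2L\Lambda)^{-1}\le\Big(I+2L\tbinom{\widehat W}{k}\big/\tbinom Nk\Big)^{-1}. \]
In the state $\rho^{\ot N}$, the observable $\widehat W$ is distributed as $W$.
\end{proof}

Theorem~\ref{thm:tolerant} follows by taking $k\approx\gamma^{-1}\log(1/\gamma)$, $N\approx k/\gamma$ and $L\approx(\frac{a+b}2)^{-k}$; see Appendix~\ref{app:tolerant}. The large number $L$ affects only the running time.

\begin{cor}\label{cor:estimate}
For $0<\gamma,\delta\le1/3$, the overlap $\omega(\rho)$ can be estimated to within $\gamma$, with failure probability at most $\delta$, from $O(\gamma^{-2}\log\frac1{\gamma\delta})$ copies of $\rho$.
\end{cor}

\begin{proof}
Maintain an interval $[l,l+w]$, initially $[0,1]$. Run the tester on fresh copies with $b=l+w/3$ and $a=l+2w/3$. Discard the lowest third of the interval if it accepts, and the highest third otherwise. Unless the tester errs, the interval still contains $\omega(\rho)$. The width is at most $\gamma$ after $r=O(\log(1/\gamma))$ rounds, and we allow error $\delta/r$ in each. The gaps decrease geometrically, so the total cost is at most a constant times that of the last round.
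\end{proof}

%------------------------------------------------------------------
\section{Implications for tensor optimisation}\label{sec:tensor}

For a tensor $X\in V$, the injective norm $\|X\|_{\rm inj}$ is the maximum of $|\braket\phi X|$ over unit product vectors $\ket\phi$. Let $\lambda_k(X)$ be the largest eigenvalue of $\Pi_k(I^{\ot(k-1)}\ot\proj X)\Pi_k$, an operator on a space of dimension $\prod_i\binom{k+d_i-1}{k}$. These numbers form the hierarchy $\mathfrak H_3$ of~\cite{WRG26}. Rescaling Theorem~\ref{thm:step} gives its rate of convergence.

\begin{cor}\label{cor:tensor}
For every complex tensor $X$, of any order, and every $k\ge1$,
\[ \|X\|_{\rm inj}^2\le\lambda_k(X)\le\Big(1-\frac1k\Big)\|X\|_{\rm inj}^2+\frac1k\|X\|_2^2 . \]
\end{cor}

One eigenvalue therefore certifies both an upper and a lower bound on $\|X\|_{\rm inj}$. By Lemma~\ref{lem:purify}, applying the corollary to a purification of an operator $M\ge0$ approximates $\max_\phi\bra\phi M\ket\phi$ to within $(\tr M)/k$. When $M\le I$, this maximum is the best acceptance probability that $n$ unentangled Merlins can achieve against the measurement $M$. The error scales with the trace of $M$ and not its operator norm, so there is no conflict with the hardness results of~\cite{HM13}.

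%------------------------------------------------------------------
\section{Optimality of the bounds}\label{sec:optimal}

Let $\ket\psi$ be bipartite, with reduced state $\sigma$ whose eigenvalues are $\mu_1\ge\mu_2\ge\cdots$. Lemma~\ref{lem:purify} recovers the known formulae (cf.~\cite{BLW23})
\begin{equation}\label{eq:bip}
\omega(\psi)=\mu_1,\qquad P_k(\psi)=\tr S_k\sigma^{\ot k}=\sum_{i_1\le\cdots\le i_k}\mu_{i_1}\cdots\mu_{i_k}.
\end{equation}
Neither quantity changes if further systems in a pure product state are appended.

If $\sigma=I/m$, then $P_k=\binom{k+m-1}{k}m^{-k}$, which is the upper bound of Theorem~\ref{thm:main}. Since $P_k\le\lambda_1\cdots\lambda_k$, the upper bounds of Theorem~\ref{thm:step} and Corollary~\ref{cor:tensor} must be attained by the same state. For any $\sigma$, \eqref{eq:bip} gives $P_k\ge(\sum_i\mu_i)^k/k!=1/k!$, which matches the limit of \eqref{eq:main} as $\omega\to0$. If $\mu=(1-\eps,\eps)$ and $k\ge2$, then
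\[ P_k=\sum_{j=0}^k(1-\eps)^{k-j}\eps^j\ge(1-\eps)^{k-1}(1+\eps^2), \]
as claimed after Theorem~\ref{thm:small}.

Between the points $\omega=1/m$, states of many systems can pass much more often than any pure bipartite state. By~\cite{BJW26}, this does not happen for two copies.

\begin{prop}\label{prop:dicke}
Every pure bipartite state with $\omega=2/3$ has $P_k\le2\,(2/3)^k$. However, there are $n$-qubit states $\ket{\psi_n}$ with $\omega(\psi_n)=2/3$ such that, for every $k$,
\[ \liminf_{n\to\infty}P_k(\psi_n)\ge\tfrac14k^{1/4}(2/3)^k . \]
\end{prop}

The proof is in Appendix~\ref{app:small}. The proposition also shows that a bound $P_k=O(\omega^k)$, as in Theorem~\ref{thm:small}, cannot extend to $\omega=2/3$.

Finally, we recall the standard lower bound for tolerant testing. Take $\gamma\le1/4$ and $a,b=\frac34\pm\frac\gamma2$. For $p\in\{a,b\}$, the state $\sqrt p\ket{00}+\sqrt{1-p}\ket{11}$ has product overlap $p$. The derivative of $\arccos\sqrt p$ has modulus at most $4/\sqrt7$ on $[b,a]$, so these two states have squared inner product $f\ge1-3\gamma^2$. By the Helstrom bound, distinguishing $N$ copies of them with error $\delta$ requires $f^N\le4\delta(1-\delta)$. Hence $N=\Omega(\gamma^{-2}\log(1/\delta))$ for $\delta\le1/3$.

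%------------------------------------------------------------------
\section{Open problems}\label{sec:open}

\begin{enumerate}
\item We have not determined the exact worst case of $P_k$ when $k\ge3$ and $1/\omega$ is not an integer. Proposition~\ref{prop:dicke} rules out the obvious candidate for large $k$. Is $P_k/\omega^k$ bounded, uniformly in $k$ and the state, for each $\omega>2/3$?
\item Do $O(\gamma^{-2})$ copies suffice for tolerant testing with constant error? Our logarithm comes from the binomial coefficient in \eqref{eq:main}, which is really present, so a better bound on $P_k$ alone will not remove it.
\item Lemma~\ref{lem:slow} uses little more than the second eigenvalue of a compressed swap operator. Does the same method give nearly optimal tolerant testers for other group orbits, such as fermionic Gaussian states?
\end{enumerate}

%------------------------------------------------------------------
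\appendix

\section{Proof of Theorem~\ref{thm:main}: soundness of the many-copy test}\label{app:main}

We prove the three lemmas of Section~\ref{sec:overview} and then combine them.

\begin{proof}[Proof of Lemma~\ref{lem:purify}]
For a product state $\ket\phi\in V$, the maximum of $|\braket{\phi,r}{\psi}|^2$ over unit vectors $\ket r\in R$ is $\|(\bra\phi\ot I)\ket\psi\|^2=\bra\phi\rho\ket\phi$. Hence $\omega(\psi)=\omega(\rho)$.

Let $\pi_V$ and $\pi_R$ be the actions of a permutation $\pi$ on the $k$ copies of $V$ and of $R$. The vector $\ket\psi^{\ot k}$ is fixed by $\pi_V\ot\pi_R$, and $\Pi_k\pi_V^{-1}=\Pi_k$. Therefore
\[ (\Pi_k\ot\pi_R)\ket\psi^{\ot k}=(\Pi_k\pi_V^{-1}\ot I)\ket\psi^{\ot k}=(\Pi_k\ot I)\ket\psi^{\ot k}. \]
Averaging over $\pi$ and taking squared norms gives $P_k(\psi)=\tr\Pi_k\rho^{\ot k}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:limit}]
For the lower bound, put $\ket h=\ket\phi^{\ot k}$ in \eqref{eq:two}, with $\ket\phi$ an optimal product state. For the upper bound, let $\ket\phi$ instead be a product of independent Haar-random states. Then $\Pi_k=D_k\,\bbE\,\phi^{\ot k}$, where $D_k=\prod_i\binom{k+d_i-1}{k}$. For a unit vector $\ket g\in H_{k-1}$,
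\[
\|M_k\ket g\|^2=D_k\,\bbE\big[\bra g\phi^{\ot(k-1)}\ket g\,|\braket\phi\psi|^2\big]
\le\omega D_k\,\bbE\bra g\phi^{\ot(k-1)}\ket g=\omega\frac{D_k}{D_{k-1}} .
\]
Finally, $D_k/D_{k-1}=\prod_i(k+d_i-1)/k$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:slow}]
First consider $k+1$ copies of a single system. Let $F_j$ swap copies $j$ and $k+1$, and let $S=S_k\ot I$. Splitting the permutations of $k+1$ objects into cosets of those that fix the last one gives the usual recursion
\[ S_{k+1}=\frac1{k+1}\Big(I+\sum_{j=1}^kF_j\Big)S . \]
Multiply on the left by $S$. We have $SS_{k+1}=S_{k+1}$. Also $SF_jS=SF_kS$ for all $j\le k$, because $F_j$ and $F_k$ are conjugate under a permutation of the first $k$ copies. Thus $(k+1)S_{k+1}=S+k\,SF_kS$, or
\begin{equation}\label{eq:compress}
SF_kS=A-\frac1kB,\qquad\text{where } A:=S_{k+1},\quad B:=S-S_{k+1}.
\end{equation}
Here $A$ and $B$ are mutually orthogonal projectors with sum $S$.

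Now return to $n$ systems, and write $A_i,B_i$ for these projectors on system $i$. For $J\subseteq[n]$ let
\[ E_J=\bigotimes_{i\in J}B_i\ot\bigotimes_{i\notin J}A_i . \]
The $E_J$ are mutually orthogonal projectors, their sum is $\Pi_k\ot I$, and $E_\emptyset=\Pi_{k+1}$. Let $F$ swap copies $k$ and $k+1$ of the whole space $V$. It is the tensor product of the $n$ single-system swaps, so \eqref{eq:compress} gives
\begin{equation}\label{eq:expand}
(\Pi_k\ot I)\,F\,(\Pi_k\ot I)=\sum_{J\subseteq[n]}\Big(-\frac1k\Big)^{|J|}E_J .
\end{equation}

Let the unit vector $\ket h\in H_k$ attain the second maximum in \eqref{eq:two}, and let $\sigma$ be its reduced state on copy $k$. Put $\ket x=\ket h\ot\ket\psi$. Then
\[ \bra xF\ket x=\tr F(\sigma\ot\psi)=\tr\sigma\psi=\lambda_k . \]
Since $\Pi_k\ot I$ fixes $\ket x$, the numbers $p_J=\bra xE_J\ket x$ form a probability distribution. For nonempty $J$ we have $(-1/k)^{|J|}\le1/k^2$. Hence \eqref{eq:expand} implies
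\[ \lambda_k=\sum_J\Big(-\frac1k\Big)^{|J|}p_J\le p_\emptyset+\frac{1-p_\emptyset}{k^2}=\frac1{k^2}+\Big(1-\frac1{k^2}\Big)p_\emptyset . \]
The lemma follows because $p_\emptyset=\|M_{k+1}\ket h\|^2\le\lambda_{k+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
The lower bound is part of Lemma~\ref{lem:limit}, and $\lambda_1=1$. For $k\ge2$ define $u_k=\frac k{k-1}(1-\lambda_k)$. Lemma~\ref{lem:slow} says that
\[ 1-\lambda_k\ge\frac{(k-1)(k+1)}{k^2}(1-\lambda_{k+1}), \]
which is exactly $u_k\ge u_{k+1}$. By Lemma~\ref{lem:limit}, $u_k\to1-\omega$. So $u_k\ge1-\omega$ for every $k\ge2$, and this rearranges to $\lambda_k\le\omega+(1-\omega)/k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lower bound holds because $\Pi_k\ge\phi^{\ot k}$ for every product state $\ket\phi$. For the upper bound, Lemma~\ref{lem:purify} lets us assume that $\rho=\psi$ is pure. As $\Pi_j=\Pi_j(\Pi_{j-1}\ot I)$, we have $\Pi_j\ket\psi^{\ot j}=M_j\Pi_{j-1}\ket\psi^{\ot(j-1)}$. Therefore $P_k(\psi)\le\lambda_1\cdots\lambda_k$, and Theorem~\ref{thm:step} gives the product in \eqref{eq:main}. Its $j$-th factor equals $\omega\,(j-1+1/\omega)/j$, which gives the binomial form. The last claim follows from the arithmetic--geometric mean inequality and $\sum_{j\le k}1/j\le1+\ln k$.
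\end{proof}

%------------------------------------------------------------------
\section{Proofs of Theorem~\ref{thm:small} and Proposition~\ref{prop:dicke}: states of high overlap}\label{app:small}

Fix a basis $\ket0,\ket1,\dots$ of each system. The \emph{weight} of a basis string in $V^{\ot k}$ is its number of nonzero symbols. Vectors of different weights are orthogonal, and $\Pi_k$ preserves weight.

\begin{lem}\label{lem:pad}
Let $1\le j\le k$, and let $\ket g\in V^{\ot j}$ be supported on strings of weight at least $t$. Then
\[ \big\|\Pi_k\big(\ket g\ot\ket{0^n}^{\ot(k-j)}\big)\big\|^2\le(j/k)^t\,\|\ket g\|^2 . \]
\end{lem}

\begin{proof}
Replacing $\ket g$ by $\Pi_j\ket g$ preserves the hypothesis and the left side, and does not increase the right side. So assume $\ket g\in H_j$.

The space $\Sym^j\bbC^d$ has an orthonormal basis $\ket{\tau;j}$ indexed by multisets $\tau$ of at most $j$ nonzero symbols. Here $\ket{\tau;j}$ is the uniform superposition of the strings of length $j$ whose nonzero symbols form $\tau$. There are $c_\tau\binom j{|\tau|}$ such strings, where $c_\tau$ does not depend on $j$. Consequently
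\[ S_k\big(\ket{\tau;j}\ot\ket0^{\ot(k-j)}\big)=\sqrt{\tbinom j{|\tau|}\big/\tbinom k{|\tau|}}\;\ket{\tau;k}, \]
and the ratio under the root is at most $(j/k)^{|\tau|}$. Taking tensor products over the $n$ systems, the map in the lemma sends an orthonormal basis of $H_j$ to mutually orthogonal vectors. A basis vector of weight $w$ has an image of squared norm at most $(j/k)^w$, and the claim follows.
\end{proof}

Both proofs below concern a state $\ket\psi=\sqrt{1-\eps}\ket{0^n}+\sqrt\eps\ket\chi$, with $\ket\chi$ a unit vector orthogonal to $\ket{0^n}$. Put $y=\sqrt{\eps/(1-\eps)}$. Since $\Pi_k$ absorbs permutations of the copies,
\begin{equation}\label{eq:series}
\Pi_k\ket\psi^{\ot k}=(1-\eps)^{k/2}\sum_{j=0}^ky^j\ket{v_j},\qquad
\ket{v_j}:=\binom kj\Pi_k\big(\ket\chi^{\ot j}\ot\ket{0^n}^{\ot(k-j)}\big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
We may assume that $\eps>0$ and, by Lemma~\ref{lem:purify}, that $\rho=\psi$ is pure. Choose the bases so that $\ket{0^n}$ is a closest product state and $\ket\psi$ has the form above. As observed in~\cite{HM13}, $\ket\chi$ has no component of weight one. Indeed, if it had one with the nonzero symbol on system $i$, then contracting $\ket\psi$ with $\bra0$ on all other systems would leave a vector of squared norm greater than $1-\eps$, and hence give a closer product state.

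Thus $\ket\chi^{\ot j}$ and $\ket{v_j}$ are supported on weights at least $2j$. For $j\ge1$, Lemma~\ref{lem:pad} gives
\[ \|\ket{v_j}\|\le\binom kj\Big(\frac jk\Big)^j\le\frac{j^j}{j!}. \]
Consecutive values of $j^j/j!$ have ratio less than $e$, and $ey\le e/\sqrt{31}<1/2$. So
\[ r:=\sum_{j=2}^ky^j\|\ket{v_j}\|\le\frac{2y^2}{1-ey}\le4y^2 . \]
Split $\ket\chi$ into its part of weight $2$ or $3$ and its part of weight at least $4$, with norms $\alpha$ and $\beta$, where $\alpha^2+\beta^2=1$. By Lemma~\ref{lem:pad}, the corresponding parts of $\ket{v_1}$ have norms at most $\alpha$ and $\beta/k\le\beta/2$. Now group the terms of \eqref{eq:series} into weight $0$, weight $2$ or $3$, and weight at least $4$. This gives
\[
\frac{P_k(\psi)}{(1-\eps)^k}\le1+y^2\alpha^2+\Big(\frac{y\beta}2+r\Big)^2
\le1+y^2\alpha^2+y^2\beta^2+\frac43r^2
\le1+y^2+\frac{64}3y^4 ,
\]
where the middle step is Cauchy--Schwarz. Since $1+y^2=1/(1-\eps)$ and $\eps\le1/32$,
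\[ P_k(\psi)\le(1-\eps)^{k-1}\Big(1+\frac{64}{3}\cdot\frac{\eps^2}{1-\eps}\Big)\le(1-\eps)^{k-1}(1+23\eps^2).\qedhere \]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dicke}]
For a bipartite state, group the terms of \eqref{eq:bip} by the number $j$ of indices different from $1$. This gives $P_k\le\sum_j\mu_1^{k-j}(1-\mu_1)^j$, which is at most $2(2/3)^k$ when $\mu_1=2/3$.

Now let $\ket\chi$ be the uniform superposition of the $n$-bit strings of weight $2$, and define
\[ \ket{\psi_n}=\sqrt{2/3}\,\ket{0^n}+\sqrt{1/3}\,\ket\chi . \]
Clearly $\omega(\psi_n)\ge2/3$. For the converse it suffices, by continuity, to consider product states proportional to $\bigotimes_i(\ket0+z_i\ket1)$. Set $q=\binom n2^{-1/2}\sum_{i<l}|z_iz_l|$. The overlap of $\ket{\psi_n}$ with such a state is at most
\[ \frac23\cdot\frac{1+\sqrt2\,q+q^2/2}{\prod_i(1+|z_i|^2)} . \]
The inequality $2|z_iz_l|\le|z_i|^2+|z_l|^2$ gives $\sqrt2\,q\le\sum_i|z_i|^2$, and Cauchy--Schwarz gives $q^2\le\sum_{i<l}|z_iz_l|^2$. The second fraction is therefore at most $1$, and $\omega(\psi_n)=2/3$.

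In \eqref{eq:series} we now have $y^2=1/2$, and $\ket{v_j}$ has weight exactly $2j$. So $P_k(\psi_n)=(2/3)^k\sum_j2^{-j}\|\ket{v_j}\|^2$. For $J\subseteq[n]$ with $|J|=2j$, let $\ket{e_J}\in H_k$ be the basis vector with a single $1$ on each system in $J$ and none elsewhere. Each string in $\ket{e_J}$ has amplitude $k^{-j}$, and there are $(2j)!/2^j$ ways to split $J$ into an ordered list of $j$ pairs. Hence
\[ \braket{e_J}{v_j}=\binom kj\,k^{-j}\,\frac{(2j)!}{2^j}\binom n2^{-j/2}. \]
Summing the squares over the $\binom n{2j}$ choices of $J$ and letting $n\to\infty$, we obtain
\[ \liminf_{n\to\infty}\frac{P_k(\psi_n)}{(2/3)^k}\ge\sum_{j=0}^k\binom{2j}j4^{-j}\prod_{i=0}^{j-1}\Big(1-\frac ik\Big)^2 . \]
For $j\le\ell:=\lfloor\sqrt k\rfloor$ we have $\prod_{i<j}(1-i/k)\ge1-j^2/(2k)\ge1/2$. Also $\binom{2j}j4^{-j}\ge1/(2\sqrt j)\ge\sqrt{j+1}-\sqrt j$ for $j\ge1$. The sum is therefore at least $\frac14\sqrt{\ell+1}\ge\frac14k^{1/4}$.
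\end{proof}

%------------------------------------------------------------------
\section{Proof of Theorem~\ref{thm:tolerant}: correctness of the tolerant test}\label{app:tolerant}

If $b<a/2$, increase $b$ to $a/2$. This makes the problem harder and reduces $\gamma$ by at most a factor of $2$. We may therefore assume that $\gamma\le b$. Let $c=b+\gamma/2$, and run Protocol~\ref{proto:tolerant} with
\[
k=\Big\lceil\frac6\gamma\ln\frac{20}{\gamma\delta^2}\Big\rceil,\qquad
N=\Big\lceil\frac{6k}\gamma\Big\rceil,\qquad
L=\Big\lceil\frac1{\delta c^k}\Big\rceil .
\]
Then $N=O(\gamma^{-2}\log\frac1{\gamma\delta})$, as required.

\paragraph{Soundness.}
Suppose that $\omega(\rho)\le b$. Each factor of the product in \eqref{eq:main} is nondecreasing in $\omega$, so $P_k(\rho)\le\binom{k+1/b-1}{k}b^k$. For $0<s<1$, the binomial series
\[ \sum_{j\ge0}\binom{j+1/b-1}{j}s^j=(1-s)^{-1/b} \]
has positive terms, so its sum bounds its $k$-th term. Taking $s=b/(b+\gamma/4)$ gives
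\[ P_k(\rho)\le\Big(1+\frac{4b}\gamma\Big)^{1/b}\Big(b+\frac\gamma4\Big)^k\le\Big(\frac5\gamma\Big)^{1/b}\Big(b+\frac\gamma4\Big)^k . \]
Since $c\le3b/2$, we have $(b+\gamma/4)/c=1-\gamma/(4c)\le e^{-\gamma/(6b)}$. Also $L\le2/(\delta c^k)$. By Lemma~\ref{lem:search}, the acceptance probability is at most
\[
2L\,P_k(\rho)\le\frac4\delta\Big(\frac5\gamma\,e^{-k\gamma/6}\Big)^{1/b}\le\frac4\delta\Big(\frac{\delta^2}4\Big)^{1/b}\le\delta .
\]

\paragraph{Completeness.}
Suppose that $\omega(\rho)\ge a$, and let $W$ be as in Lemma~\ref{lem:search}. We have $N\gamma^2\ge6k\gamma\ge36\ln(2/\delta)$, so Hoeffding's inequality gives
\[ \Pr\big[W<(a-\gamma/3)N\big]\le e^{-2N\gamma^2/9}\le\delta/2 . \]
Outside this event, $k\le\gamma N/6$ implies that $(W-k)/N\ge a-\gamma/2=c$, and so
\[ \binom Wk\Big/\binom Nk=\prod_{i=0}^{k-1}\frac{W-i}{N-i}\ge c^k . \]
By Lemma~\ref{lem:search}, the rejection probability is at most $\delta/2+1/(2Lc^k)\le\delta$.

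\paragraph{Implementation.}
We count arbitrary two-qubit gates. The state $\ket u$, stored as a superposition of $N$-bit strings, can be prepared with $\poly(N)$ gates, which also implements step 2(b). For step 2(a) we use the standard circuit for symmetrisation~\cite{BBD97}. Controlled on $T$, move the selected copies to the first $k$ positions. For each system, prepare an ancilla in the uniform superposition of the $k!$ permutations, apply the permutation it specifies to those $k$ copies of the system, and undo the preparation. Flip a flag qubit if all $n$ ancillas are zero, reverse all the preceding steps, and measure the flag.

A vector in the range of $Q$ leaves all the ancillas zero, and a vector in its kernel has no amplitude on that outcome. The circuit therefore performs the projective measurement $\{Q,I-Q\}$, using $\poly(N,n,\log d)$ gates. Finally, $c\ge\gamma$, so for constant $\delta$ the number of rounds is $L=O(\gamma^{-k})=2^{O(\gamma^{-1}\log^2(1/\gamma))}$. \qed

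%------------------------------------------------------------------
\end{document}
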